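# A nearly single-exponential bound on the chromatic number of odd-hole-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no odd hole and with clique number ω ≥ 2 has chromatic number at most $2^{17\omega\log^2\omega}$. The best previous bound, due to Scott and Seymour, was doubly exponential. The main step is an approximate form of the Hoàng–McDiarmid conjecture: such a graph can be partitioned into $\omega^{O(\log\omega)}$ sets, each with clique number less than ω.

## 1. Introduction

A *hole* is an induced cycle of length at least four. Graphs with no odd hole and no odd antihole satisfy χ = ω [4]. Much less is understood when only odd holes are excluded. Chudnovsky, Scott, Seymour and Spirkl [5] showed how to recognize these graphs in polynomial time, and remarked that they seem far less structured than perfect graphs. The basic quantitative question is how far χ can exceed ω.

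Gyárfás conjectured in 1985 that χ is bounded by a function of ω for these graphs. Scott and Seymour [10] proved this, with the bound
$$\chi\le 2^{2^{\omega+2}}.$$
To my knowledge, no bound better than doubly exponential has been obtained since. See [11] for a survey.

Hoàng and McDiarmid [7] conjectured that every odd-hole-free graph with an edge can be partitioned into two sets of smaller clique number. This would give $\chi\le 2^{\omega-1}$. We obtain that bound up to a factor $O(\log^2\omega)$ in the exponent. Logarithms are to base 2.

**Theorem 1.** Every odd-hole-free graph with clique number ω ≥ 2 has chromatic number at most $2^{17\omega\log^2\omega}$.

**Theorem 2.** The vertices of every odd-hole-free graph with clique number at most ω, where ω ≥ 2, can be coloured with at most $\omega^{17\log\omega}$ colours so that no inclusion-wise maximal clique with at least two vertices is monochromatic.

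Each colour class in Theorem 2 has clique number at most ω − 1. Induction gives $\chi\le\prod_{i=2}^{\omega} i^{17\log i}$, which proves Theorem 1.

The number of colours in Theorem 2 cannot be a constant, even for perfect graphs [2]. The Hoàng–McDiarmid conjecture concerns only maximum cliques. We do not settle it, nor the question of a polynomial bound on χ.

**Method.** Scott and Seymour colour one level of a breadth-first search by first colouring the previous level properly. This squares the bound at each step of the induction on ω. We avoid colouring the previous level. Instead we show that its clique number can in effect be *halved* at the price of a factor polynomial in ω. Section 3 does this under a parity assumption, and Section 4 removes the assumption.

We borrow three ideas. Levellings and the cograph of path parities come from [10]. Halving the clique number by means of complete pairs is used in [12]. The parity count in Lemma 5 is the stable-set case of the Roussel–Rubio argument [9, 8]; a related statement is 3.1 of [5].

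## 2. Preliminaries and a peeling lemma

Throughout, $G$ is a finite odd-hole-free graph with clique number at most ω, where ω ≥ 2. We identify vertex sets with induced subgraphs. Cliques and connected sets are nonempty.

Write $N(A)$ for the set of vertices with a neighbour in $A$, and put $X_D=X\cap N(D)$. A set $X$ *covers* a disjoint set $B$ if $B\subseteq N(X)$. If $X$ is a minimal cover of $B$, each $x\in X$ has a *private neighbour* in $B$, adjacent to no other vertex of $X$. Two disjoint sets are *complete* if all edges between them are present, and *anticomplete* if none are.

A *path through $D$* is an induced path of length at least two with interior in $D$ and ends outside $D$. If $D$ is connected, any two nonadjacent vertices of $N(D)\setminus D$ are joined by such a path. Since there is no odd hole:

> **(P)** If $D$ and $R$ are anticomplete, then a path through $D$ and a path through $R$ with the same ends have the same parity.

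Colourings need not be proper. A colouring is *$A$-good* if every monochromatic clique has a common neighbour in $A$.

A *parity graph* is a graph in which any two induced paths with the same ends have the same parity. A *split* is a partition $(V_1,V_2)$ of the vertex set, with $|V_1|,|V_2|\ge2$, such that the edges between the parts are exactly all pairs between some $U_1\subseteq V_1$ and some $U_2\subseteq V_2$. We use two known facts.

- **(F1)** Graphs with no induced four-vertex path $P_4$ are perfect and transitively orientable. Both follow from their decomposition by disjoint unions and joins [13].
- **(F2)** Parity graphs are perfect (see [1]). Every connected parity graph is bipartite, is complete, or has a split [6].

Suppose $X$ covers $B$. A *$k$-layout* of $(X,B)$ is a sequence of *cells* $(A_1,B_1),\dots,(A_n,B_n)$, each given one of $k$ colours, such that the $B_i$ partition $B$, each *bag* $A_i\subseteq X$ covers $B_i$, and:

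> **(L)** If cells $i<j$ have the same colour and there is an edge between $B_i$ and $B_j$, then $A_i$ is anticomplete to $A_j\cup B_j$.

Bags may overlap and cells may be empty. A layout restricts to any subset of $B$.

**Lemma 3 (peeling).** Let $X$ cover $B$, and let some subsets of $X$ be called *small*. Suppose that for every $X'\subseteq X$ there is a collection of *states* $(D,A)$, where $D\subseteq B$ is connected and covered by $X'$, and $A$ is a nonempty small subset of $X'_D$, with the following properties.

1. Every connected $D\subseteq B$ covered by $X'$ occurs in a state.
2. If $(D,A)$ is a state and $D'$ is a component of $D\setminus N(A)$, then either
   - (a) there is a state $(D',A')$ with $A$ anticomplete to $X'_{D'}\setminus A'$, or
   - (b) $X'_{D'}\setminus N(x)$ is small for some $x\in X'$.

Then $(X,B)$ has a $2\omega$-layout with small bags.

*Proof.* We show by induction on $\omega(X')$ that $(X',B\cap N(X'))$ has a $2\omega(X')$-layout with small bags. This is trivial when $X'=\emptyset$.

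We build a rooted forest. For each component $D$ of $B\cap N(X')$, choose a state $(D,A)$ as a root. A state $(D,A)$ receives one child for each component $D'$ of $D\setminus N(A)$.

- If (a) holds, the child is the state $(D',A')$, and we continue from it.
- Otherwise the child is the leaf $(D',A')$, where $A'=X'_{D'}\setminus N(x)$ is given by (b). Its *residue* $D'\setminus N(A')$ is covered by $X'\cap N(x)$.

The process ends because the sets $D$ shrink. Each node $(D,A)$ gives a cell $(A,D\cap N(A))$. These cells and the residues partition $B\cap N(X')$. Order the cells by depth and colour them by the parity of their depth.

The sets $D$ of incomparable nodes are anticomplete. Hence an edge between two cells of the same colour joins a node $(D,A)$ to a descendant $(D'',A'')$ at least two generations lower. The child $(D',A')$ between them arose from (a). Now $A$ is anticomplete to $D''\subseteq D'$. It is also anticomplete to $A''$, since $A''\subseteq X'_{D''}\subseteq X'_{D'}\setminus A'$. So (L) holds for these cells.

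Since $\omega(X'\cap N(x))<\omega(X')$, each residue has a layout with small bags using $2\omega(X')-2$ further colours. Distinct residues are anticomplete, so they can share these colours. Append their layouts to the sequence. ∎

## 3. Even covers

Call $(X,B)$ an *even cover* if $X$ covers $B$ and every path through $B$ with ends in $X$ has even length. By (P), the parity condition holds whenever some vertex is complete to $X$ and anticomplete to $B$.

**Theorem 4.** If $(X,B)$ is an even cover and $\omega(X)\le s$, where $s\ge1$ is an integer, then $B$ has an $X$-good colouring with at most $(17\omega^5)^{\lfloor\log s\rfloor}$ colours.

Every even cover has the following two properties.

> **(1)** If $yy'$ is an edge of $B$, then $(X\cap N(y))\setminus N(y')$ is complete to $(X\cap N(y'))\setminus N(y)$.
>
> **(2)** Let $P$ be a path of length at least three with ends $x,x'\in X$, interior in $B$, and no chord except possibly $xx'$. Then $P$ is odd if and only if $xx'$ is an edge.

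### 3.1 A domination lemma

**Lemma 5.** Let $(X,B)$ be an even cover, and let $x,q_1,\dots,q_t,x''$ be a path through $B$ with ends in $X$. Let $F\subseteq X$ consist of vertices that are adjacent to $x$, nonadjacent to $x''$, and adjacent to some $q_i$. Then $F$ is covered by at most ω of the vertices $q_i$.

*Proof.* Note that $t$ is odd and $\omega(F)\le\omega-1$. Use $q_1$ as one covering vertex, and delete its neighbours from $F$.

Let $f\in F$, and let $q_i$ and $q_j$ be its first and last neighbours among $q_1,\dots,q_t$. The hole $x,q_1,\dots,q_i,f$ shows that $i$ is even. The induced path $f,q_j,\dots,q_t,x''$ shows that $j$ is odd.

We claim that every nonempty stable set $T\subseteq F$ has a common neighbour among the $q_i$. For $f\in T$, let $E_f$ be the set of edges $q_iq_{i+1}$ with both ends adjacent to $f$. Given a nonempty $U\subseteq T$, mark the $q_i$ that have a neighbour in $U$. Consider consecutive marked vertices $q_i,q_j$, with $i<j$.

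- If some $f\in U$ is adjacent to both, then $j-i$ is 1 or even, as there is no odd hole.
- Otherwise $f,q_i,\dots,q_j,f'$ is an induced path for some $f,f'\in U$, so $j-i$ is even.

Thus $j-i$ is odd exactly when $q_iq_j\in\bigcup_{f\in U}E_f$. The first marked index is even and the last is odd, so $|\bigcup_{f\in U}E_f|$ is odd. By inclusion–exclusion,
$$\Big|\bigcap_{f\in T}E_f\Big|\equiv\sum_{\emptyset\ne U\subseteq T}\Big|\bigcup_{f\in U}E_f\Big|\equiv 2^{|T|}-1\equiv1\pmod 2 .$$
This proves the claim.

If $F\neq\emptyset$, take a maximal stable set $T$ of $F$ and a common neighbour $q$ of $T$ among the $q_i$. Let $Y$ be a clique in $F\setminus N(q)$. Every vertex of $Y$ has a neighbour in $T$. These neighbourhoods in $T$ form a chain, since two incomparable ones would give a 5-hole through $q$. Hence $Y$ has a common neighbour in $T$.

It follows that $\omega(F\setminus N(q))<\omega(F)$. Repeating this at most ω − 1 times covers $F$. ∎

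### 3.2 The cost function

We prove Theorem 4 by induction on $s$. If $X$ is stable, then by (1) the neighbourhoods in $X$ of the vertices of any clique of $B$ form a chain of nonempty sets. So one colour suffices.

Now let $s\ge2$ and $m=(17\omega^5)^{\lfloor\log s\rfloor-1}$. For $A\subseteq X$, define the *cost* $c(A)$ to be the least $k$ such that, for every $A'\subseteq A$, the set $B\cap N(A')$ has an $A'$-good $k$-colouring. Cost is monotone and subadditive, and stable sets have cost at most 1. The induction hypothesis gives:

> **(3)** If $\omega(A)\le s/2$, then $c(A)\le m$. In particular, if two subsets of $X$ are complete to each other, one of them has cost at most $m$.

Layouts combine good colourings as follows.

> **(4)** Suppose $X^*\subseteq X$ covers $E\subseteq B$, and $(X^*,E)$ has a $k$-layout whose bags have cost at most $M$. Then $E$ has an $X$-good colouring with $kM$ colours.

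To see this, give each $B_i$ an $A_i$-good $M$-colouring, and pair it with the colour of the cell. Let $Y$ be a monochromatic clique, and let $j$ be the last cell it meets. Choose $y'\in Y\cap B_j$ and a common neighbour $a\in A_j$ of $Y\cap B_j$. Any $y\in Y\cap B_i$ with $i<j$ has a neighbour in $A_i$. By (L), that neighbour is nonadjacent to both $a$ and $y'$. So $y$ is adjacent to $a$ by (1). This proves (4).

Call $y\in B$ *light* if $c(X\cap N(y))\le\omega m$, and *heavy* otherwise.

> **(5)** Every clique of heavy vertices has a common neighbour in $X$.

Indeed, by (1) and (3), each edge of the clique can be oriented $y\to y'$ so that $(X\cap N(y))\setminus N(y')$ has cost at most $m$. This tournament has a directed Hamiltonian path $y_1,\dots,y_t$, with $t\le\omega$. If there is no common neighbour, then $X\cap N(y_1)$ lies in the union of the sets $(X\cap N(y_i))\setminus N(y_{i+1})$. Then $y_1$ is light, a contradiction.

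### 3.3 A second cover by light vertices

**Lemma 6.** Let $R,E\subseteq B$ be anticomplete, where $R$ is connected and all its vertices are light. Let $X^*\subseteq X$ cover $E$ and be covered by $R$. Then $E$ has an $X$-good colouring with $8\omega^5m$ colours.

*Proof.* Call a set small if its cost is at most $4\omega^4m$. By (4), it suffices to verify the hypothesis of Lemma 3 for $(X^*,E)$. Fix $X'\subseteq X^*$, and put $b=2\omega^3m$.

We first establish three facts. In each, $D\subseteq E$ is connected and $x\in X'$ has no neighbour in $D$.

> **(6)** Let $x',x''\in X'_D$ be distinct, with $x'$ adjacent to $x$, and $x''$ adjacent to neither. Then $x'$ has a neighbour in the interior of every path through $R$ from $x$ to $x''$.

Otherwise that path, the edge $xx'$, and a path through $D$ from $x'$ to $x''$ form a hole. Both paths are even, so the hole is odd.

> **(7)** Either $c(X'_D\setminus N(x))\le m$ or $c(X'_D\cap N(x))\le b$.

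Suppose the first inequality fails. By (3), $X'_D\setminus N(x)$ contains a clique $K$ with $|K|>s/2$. Let $x''\in K$. By (6) and Lemma 5, the nonneighbours of $x''$ in $X'_D\cap N(x)$ are covered by at most ω vertices of $R$. So they have cost at most $\omega^2m$. The vertices of $X$ complete to $K$ have cost at most $m$, by (3). The total is at most $\omega^3m+m\le b$.

Enumerate $R$ as $r_1,r_2,\dots$ so that every initial segment is connected. For $u\in X'$, let $\gamma(u)$ be the least $i$ such that $u$ is adjacent to $r_i$. A *grade* is the set of vertices with a given value of γ. Each grade has cost at most $\omega m$. Applying (6) to a path through an initial segment gives:

> **(8)** Let $x',x''\in X'_D$, with $x'$ adjacent to $x$ and $\gamma(x')>\max(\gamma(x),\gamma(x''))$. Then $x''$ is adjacent to $x$ or to $x'$.

For connected $D\subseteq E$ covered by $X'$, declare $(D,A)$ a state if $A$ is a nonempty small subset of $X'_D$ and

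> **(∗)** every $h\in A$ is adjacent to every $u\in X'_D\setminus A$ with $\gamma(u)<\gamma(h)$.

Every such $D$ occurs in a state: take for $A$ the vertices of $X'_D$ with least γ.

Let $(D,A)$ be a state, let $D'$ be a component of $D\setminus N(A)$, and put $U=X'_{D'}$. Then $\emptyset\ne U\subseteq X'_D\setminus A$. Assume that (b) of Lemma 3 fails. By (7) applied to $D'$,
$$c(U\cap N(x))\le b\quad\text{for all }x\in A.$$
We define three subsets of $U$.

**The set $W_0$.** Choose $h\in A$ with $\gamma(h)$ largest, and let $W_0=\{u\in U:\gamma(u)\le\gamma(h)\}$. By (∗), $W_0$ lies in the union of $U\cap N(h)$ and one grade. So $c(W_0)\le b+\omega m$.

**The set $W_1$.** Starting from the empty set, add the vertices of $U\setminus W_0$ one grade at a time, in increasing order. Stop when the cost exceeds $\omega b+m$ or no vertices remain. The resulting set satisfies $c(W_1)\le\omega b+m+\omega m$.

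**The set $W_2$.** Let $W_2=(U\cap N(A))\setminus(W_0\cup W_1)$. We claim that $c(W_2)\le m$. We may assume $W_2\ne\emptyset$, so that $c(W_1)>\omega b+m$. If $x'\in W_2$ is adjacent to $x\in A$, then (8) gives $W_1\setminus N(x')\subseteq N(x)$. Hence $c(W_1\setminus N(x'))\le b$. So for any clique $K\subseteq W_2$, the vertices of $W_1$ complete to $K$ have cost greater than $m$. By (3) they contain a clique of size greater than $s/2$, and therefore $|K|<s/2$. The claim follows from (3).

Put $A'=W_0\cup W_1\cup W_2$. This set is nonempty, and
$$c(A')\le(\omega+1)b+(2\omega+2)m\le4\omega^4m.$$
By construction, $A$ is anticomplete to $U\setminus A'$.

It remains to check (∗) for $(D',A')$. It is vacuous for vertices of $W_0\cup W_1$. For vertices of $W_2$ it follows from (8), since no vertex of $U\setminus A'$ has a neighbour in $A$. Thus (a) holds. ∎

### 3.4 Completing the proof of Theorem 4

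Give all heavy vertices one colour, using (5). For each component $C$ of the light vertices, choose $x_0\in X$ with a neighbour in $C$, and give $C\cap N(x_0)$ a second colour. The components of the uncoloured set can share colours, so it suffices to treat one component $D_0$ of $C\setminus N(x_0)$.

Choose $r\in C\cap N(x_0)$ with a neighbour in $D_0$. Let $L_i$ be the set of vertices at distance $i$ from $r$ in $D_0\cup\{r\}$. We use separate palettes for odd and even levels, so it suffices to colour one level $L_k$, with $k\ge1$.

For $x\in X\cap N(L_k)$, let $\ell(x)$ be the least $i$ such that $x$ has a neighbour in $L_i$. Partition these vertices into
$$X^0=\{\ell=0\},\quad X^1=\{1\le\ell\le k-2\},\quad X^2=\{1\le\ell=k-1\},\quad X^3=\{\ell=k\}.$$
The sets $E^i=L_k\cap N(X^i)$ have union $L_k$. We colour them with disjoint palettes. A vertex in several of them keeps any one of its colours.

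If $\ell(x)\ge1$, all paths through $D_0$ from $r$ to $x$ have the same parity: prepend $x_0$ and apply (2). One such path has length $\ell(x)+1$. For $p\in L_{k-1}$ and $x\in X^2\cup X^3$, any path through $L_k$ from $p$ to $x$ extends, by a shortest path from $r$ to $p$, to a path through $D_0$. Consequently:

> **(9)** A path through $L_k$ from $p\in L_{k-1}$ to $x$ is odd if $x\in X^2$, and even if $x\in X^3$.

**The set $E^0$.** Since $r$ is light, $\omega m$ colours suffice.

**The set $E^1$.** If $X^1\neq\emptyset$, apply Lemma 6 with $R=L_0\cup\dots\cup L_{k-2}$. It shows that $8\omega^5m$ colours suffice.

**The set $E^2$.** We show that $2\omega^2m$ colours suffice, using (4) and Lemma 3. Here small means of cost at most $\omega m$. We may assume $k\ge2$. By (9), if $p\in L_{k-1}$ is adjacent to $y\in L_k$, then $p$ is complete to $X^2\cap N(y)$.

For $X'\subseteq X^2$, take as states the pairs $(D,X'_D\cap N(p))$, where $p\in L_{k-1}$ has a neighbour in $D$. The second entry is nonempty by the preceding observation, and small because $p$ is light.

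Let $(D,A)$ be a state defined by $p$, and let $D'$ be a component of $D\setminus N(A)$. Then $p$ is anticomplete to $D'\cup X'_{D'}$. Choose any state $(D',A')$, defined by $p'$ say.

For $x\in A$, take an induced path $Q$ from $x$ to $p'$ with interior in $\{p\}\cup L_0\cup\dots\cup L_{k-2}$. It may be a single edge. For $x'\in X'_{D'}\setminus A'$, take a path $P$ through $D'$ from $p'$ to $x'$. By (9), $P$ is odd. The path $Q\cup P$ has no chord except possibly $xx'$. By (2), $x$ is adjacent to $x'$ exactly when $Q$ is even.

Thus each $x\in A$ is complete or anticomplete to $X'_{D'}\setminus A'$. If some $x$ is complete, (b) holds. Otherwise (a) holds.

**The set $E^3$.** We show that ω colours suffice. Put $M(y)=X^3\cap N(y)$. Let $H$ be the graph on $E^3$ consisting of those edges $yy'$ of $G$ for which $M(y)$ and $M(y')$ are incomparable under inclusion.

Suppose $yy'\in E(H)$ and $p\in L_{k-1}$ is adjacent to $y$. Then $p$ is adjacent to $y'$, since otherwise $p,y,y',x'$ contradicts (9) for $x'\in M(y')\setminus M(y)$. So each component $K$ of $H$ has a common neighbour $p\in L_{k-1}$, and $p$ is anticomplete to $X^3$.

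Let $W\subseteq X^3$ be a minimal cover of $K$, and let $y_x\in K$ be a private neighbour of each $x\in W$. Distinct $x,x'\in W$ are adjacent if and only if $y_x,y_{x'}$ are. One direction is (1). The other holds because $p,y_x,x,x',y_{x'}$ is not a 5-hole.

An induced path $x_1,x_2,x_3,x_4$ in $W$ would therefore give the odd path $x_1,y_{x_1},y_{x_2},y_{x_3},y_{x_4},x_4$ through $B$. So $W$ is $P_4$-free. By (F1) it is a union of ω stable sets, and $K$ has an $X^3$-good ω-colouring. Use the same ω colours for all components $K$.

Let $Y\subseteq E^3$ be a monochromatic clique of $G$. Choose $y\in Y$ with $|M(y)|$ least, and let $Y_0$ be the component of $H[Y]$ containing $y$. Then $Y_0$ has a common neighbour in $X^3$.

Let $y'\in Y\setminus Y_0$. The set $M(y')$ is comparable with $M(u)$ for every $u\in Y_0$, and it contains $M(y)$. If it contains $M(u)$ and $uu'$ is an edge of $H[Y_0]$, then it contains $M(u')$, since otherwise $M(u)\subseteq M(y')\subseteq M(u')$. Hence $M(y')\supseteq M(u)$ for all $u\in Y_0$. So the common neighbour of $Y_0$ is adjacent to all of $Y$.

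In total we have used at most
$$2+2\,(\omega m+8\omega^5m+2\omega^2m+\omega)\le17\omega^5m$$
colours. This proves Theorem 4. ∎

## 4. Removing the parity assumption

**Lemma 7.** Let $T$ be a connected graph with clique number at most ω, and let $\emptyset\neq Z_0\subseteq V(T)$. Suppose that for all $z,z'\in Z_0$, all induced paths between $z$ and $z'$ have the same parity $\pi(z,z')\in\{0,1\}$, where $\pi(z,z)=0$. Then $Z_0$ can be partitioned into at most $2\omega$ stable sets, each with a linear order such that
$$z<z'<z''\ \text{ and }\ \pi(z,z')=\pi(z',z'')=1\quad\Longrightarrow\quad\pi(z,z'')=1.\tag{10}$$

*Proof.* Replace $T$ by a minimal connected induced subgraph containing $Z_0$. Let $K$ be a block of $T$, and let $u\in K$. By minimality, the component of $T-E(K)$ containing $u$ meets $Z_0$. Fix an induced path from $u$ to $Z_0$ in that component. For distinct $u,u'\in K$, these fixed paths extend every induced path between $u$ and $u'$ to an induced path between two vertices of $Z_0$. Thus every block is a parity graph, and hence so is $T$.

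*Claim.* Given vertices $t_1,\dots,t_5$ of a connected parity graph, there are $i\ne j$ such that $d(t_i,t_l)+d(t_j,t_l)$ has the same parity for all three other indices $l$.

We use induction on the number of vertices. The claim is clear if two of the $t_i$ coincide, or if the graph is bipartite or complete. Otherwise (F2) gives a split $(V_1,V_2)$, with sets $U_1,U_2$ as in the definition. For $u\in V_1$ and $w\in V_2$,
$$d(u,w)=d(u,U_1)+1+d(w,U_2).$$
We may assume that $V_1$ contains at most two of the $t_i$. If it contains exactly two, these two work. Otherwise delete all of $V_1$ except one vertex $u\in U_1$, and move the $t_i$ in $V_1$, if any, to $u$. The result is a smaller connected parity graph. Modulo 2, the distances from the moved vertex to the other four all change by the same amount, and the other distances are unchanged. Such a change does not affect the conclusion, so induction proves the claim.

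Fix $z_0\in Z_0$. By (F2), partition $Z_0$ into ω stable sets, and divide each according to the value of $\pi(z_0,\cdot)$. On each resulting part, form the graph whose edges are the pairs with π = 1.

Suppose this graph has an induced $P_4$. It does not contain $z_0$, which is isolated in its part. Apply the claim to these four vertices and $z_0$. We obtain either two vertices of the $P_4$ with the same neighbours among the other two, or one vertex adjacent to all or none of the other three. Both are impossible.

By (F1) the graph has a transitive orientation. Any linear extension of it satisfies (10). ∎

### Proof of Theorem 2

We may assume that $G$ is connected and has at least two vertices. We colour $G$ so that every monochromatic clique has a common neighbour. Put $\kappa=(17\omega^5)^{\lfloor\log\omega\rfloor}$.

Let $L_0,L_1,\dots$ now be the distance levels from a vertex of $G$. We show that $4\omega^4\kappa$ colours suffice for each component of each level. With separate palettes for odd and even levels, the total is then at most
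$$8\omega^4\kappa\le\omega^{7+10\log\omega}\le\omega^{17\log\omega}.$$

One colour suffices for $L_0$, and one for $L_1$. The pair $(L_1,L_2)$ is an even cover, so κ colours suffice for $L_2$.

Let $k\ge3$, and let $B_0$ be a component of $L_k$. Put $X_0=L_{k-1}\cap N(B_0)$, and let $Z_0\subseteq L_{k-2}$ be a minimal cover of $X_0$. The set $R=L_0\cup\dots\cup L_{k-3}$ is connected, covers $Z_0$, and is anticomplete to $X_0\cup B_0$.

**Step 1: partitioning $Z_0$.** Let $z,z'\in Z_0$ be distinct and nonadjacent, with private neighbours $x,x'\in X_0$. The connected set $B_0\cup\{x,x'\}$ is anticomplete to $(R\cup Z_0)\setminus\{z,z'\}$. By (P), all induced paths between $z$ and $z'$ in $R\cup Z_0$ have the same parity. So Lemma 7 applies with $T=R\cup Z_0$.

Fix one of the at most $2\omega$ ordered stable sets $Z$ that it gives, and put $X_1=X_0\cap N(Z)$. Comparison with a path through $R$ shows:

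> **(11)** Every path through $X_1$ between $z,z'\in Z$ has parity $\pi(z,z')$. In particular, $\pi(z,z')=0$ if $z,z'$ have a common neighbour in $X_1$.

We also have:

> **(12)** Let $x,x'\in X_1$ be distinct and nonadjacent, and let $z,z'\in Z$ be any neighbours of $x,x'$ respectively. Every path through $B_0$ from $x$ to $x'$ has parity $\pi(z,z')$.

Indeed, if $z$ or $z'$ is adjacent to both $x$ and $x'$, then the path is even by (P), and $\pi(z,z')=0$ by (11). Otherwise extend a path through $R$ from $z$ to $z'$ by $x$ and $x'$, and apply (P).

**Step 2: partitioning $X_1$.** For $x\in X_1$, let $z(x)$ be its first neighbour in $Z$. Write $x\prec x'$ if $x,x'$ are adjacent, $z(x)<z(x')$, and $\pi(z(x),z(x'))=1$.

This relation is transitive. Suppose $x\prec x'\prec x''$. By (10), all three pairs among $z(x),z(x'),z(x'')$ have π = 1. By (11), no two of them have a common neighbour in $X_1$. If $x,x''$ were nonadjacent, then $z(x),x,x',x'',z(x'')$ would be an even induced path, contrary to (11).

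Chains of ≺ are cliques, so $X_1$ can be partitioned into ω antichains. Fix one antichain $X$. Then:

> **(13)** If $x,x'\in X$ are adjacent and $z(x)\le z(x')$, then $z(x')$ is adjacent to $x$.

Otherwise $z(x),x,x',z(x')$ is an odd induced path, and (11) gives $x\prec x'$.

Put $B=B_0\cap N(X)$. The set $B_0$ is the union of at most $2\omega^2$ such sets $B$. So it remains to find an $X$-good colouring of $B$ with $2\omega^2\kappa$ colours.

**Step 3: a layout.** Call a subset of $X$ small if it has a common neighbour in $Z$. We verify the hypothesis of Lemma 3. For $X'\subseteq X$, take as states the pairs $(D,X'_D\cap N(z))$ with $z\in Z$ and with nonempty second entry.

Let $(D,A)$ be a state defined by $z$, let $D'$ be a component of $D\setminus N(A)$, and put $U=X'_{D'}$. Then $z$ has no neighbour in $U$. We claim:

> **(14)** Let $x\in A$, and let $x',x''\in U$ be distinct, with $x'$ adjacent to $x$, and $x''$ adjacent to neither. Then $Z\cap N(x'')\subseteq N(x')$.

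By (13), $x$ and $x'$ have a common neighbour in $Z$. So by (12), paths through $B_0$ from $x$ to $x''$ and from $x'$ to $x''$ all have the same parity. Suppose $z''\in Z$ is adjacent to $x''$ but not to $x'$. Take a path $Q$ through $R\cup\{z,z''\}$ from $x$ to $x''$, and a path $P$ through $D'$ from $x'$ to $x''$. By (P), $Q$ and $P$ have the same parity. With the edge $xx'$ they form an odd hole. This proves (14).

Choose $x^*\in U$ with $z^*=z(x^*)$ as late as possible, and put $A'=U\cap N(z^*)$. Then $(D',A')$ is a state.

Let $u\in U\setminus A'$. By (13), $u$ is nonadjacent to $x^*$. Also $z(u)<z^*$, so $z(u)$ is nonadjacent to $x^*$. Thus $u$ and $x^*$ have incomparable neighbourhoods in $Z$. By (14), no $x\in A$ is adjacent to exactly one of them.

So each $x\in A$ is complete or anticomplete to $U\setminus A'$, and (a) or (b) holds. Lemma 3 gives a $2\omega$-layout $(A_i,B_i)$ of $(X,B)$ in which every bag has a common neighbour in $Z$.

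**Step 4: the colouring.** Each $(A_i,B_i)$ is an even cover, since $Z$ is anticomplete to $B_0$. By Theorem 4, $B_i$ has an $A_i$-good κ-colouring.

For $y\in B_i$, choose a neighbour $x_y\in A_i$, and put $z_y=z(x_y)$. For $y,y'\in B$, write $y\prec y'$ if $y,y'$ are adjacent, $z_y<z_{y'}$, and $\pi(z_y,z_{y'})=1$.

This relation is also transitive. Suppose $y\prec y'\prec y''$. By (10), all three pairs among $z_y,z_{y'},z_{y''}$ have π = 1. By (11) and (13), the vertices $x_y,x_{y'},x_{y''}$ are distinct and pairwise nonadjacent. By (12), no two of them have a common neighbour in $B_0$. If $y,y''$ were nonadjacent, then $x_y,y,y',y'',x_{y''}$ would be an even induced path, contrary to (12).

Partition $B$ into ω antichains of ≺. Colour each vertex by the triple consisting of the colour of its cell, its colour within the cell, and its antichain. This uses $2\omega^2\kappa$ colours.

Let $Y$ be a monochromatic clique, and let $j$ be the last cell it meets. Choose $y'\in Y\cap B_j$, a common neighbour $a\in A_j$ of $Y\cap B_j$, and a common neighbour $z\in Z$ of $A_j$. Suppose some $y\in Y\cap B_i$, with $i<j$, is nonadjacent to $a$.

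By (L), $x_y$ is anticomplete to $\{a,x_{y'},y'\}$. So $x_y,y,y',a$ is an odd path through $B_0$, and (12) gives $\pi(z_y,z)=1$. Now apply (12) to a path through $B_0$ from $x_y$ to $x_{y'}$. Both $z$ and $z_{y'}$ are neighbours of $x_{y'}$, so
$$\pi(z_y,z_{y'})=\pi(z_y,z)=1.$$
Then $y$ and $y'$ are comparable under ≺, a contradiction.

Hence $a$ is a common neighbour of $Y$. This proves Theorem 2, and with it Theorem 1. ∎
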